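# Rate of convergence in the central limit theorem for the Shannon information of random walks on groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Let $(Z_n)$ be a random walk with step law $\mu$ and asymptotic entropy $h$ on a countable group $\Gamma$. We study the Gaussian approximation of $-\log\mu^{*n}(Z_n)$, centred at $nh+\frac12\log n$, and of the Green distance from $e$ to $Z_n$. The only moment condition is $\sum_g\mu(g)|\log\mu(g)|^3<\infty$. If $\Gamma$ is acylindrically hyperbolic, we prove a Berry–Esseen theorem with the optimal rate $n^{-1/2}$. If $\Gamma$ is a discrete Zariski dense subgroup of $SL_d(\mathbb R)$, we obtain the rate $n^{-1/2}\log^2 n$. No symmetry and no moment of the length of the steps is assumed.*

## I. INTRODUCTION

*Throughout, $\Gamma$ is a countable non-amenable group and $\mu$ is a probability whose support generates $\Gamma$ as a semigroup. The steps $(g_i)_{i\in\mathbb Z}$ are independent with law $\mu$, and $Z_0=e$, $Z_i=Z_{i-1}g_i$. We set*
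$$G(x)=\sum_{n\ge0}\mu^{*n}(x),\qquad A(x)=-\log\frac{G(x)}{G(e)},\qquad A_n=A(Z_n),\qquad I_n=-\log\mu^{*n}(Z_n).$$

When $\mu$ has finite entropy, the Shannon theorem of Derriennic [De] and Kaimanovich–Vershik [KV] says that $I_n/n$ tends almost surely to $h=\lim\mathbb E I_n/n$. The Green distance $A_n$ has the same speed [BHM]. For a memoryless source, the error in Shannon's theorem is described by the Berry–Esseen theorem, which leads to Strassen's expansion [St]. Our aim is to obtain the corresponding statement on a group, where $\mu^{*n}(Z_n)$ is a sum over all paths with the same endpoint.

The usual approach applies transfer operators to the Martin kernel, as in [Go2]. It requires a regular Martin boundary. Even on hyperbolic groups, the Martin boundary can differ from the geometric one for measures with exponential tails [Go1]. We use no boundary. We count the factorisations of an element in terms of its probability rather than its length, and deduce that $A_n$ is additive up to $O(\log n)$. In negative curvature, the same count shows that two random paths with a common endpoint must meet. Fomin's identity [Fo] then removes the logarithms.

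The results are stated in § II under two abstract hypotheses. These are checked in § III, and the theorems are proved in § IV.

As an illustration, let $\Gamma$ be finitely generated and let $\mu$ have a third moment for a word metric. The law of $(I_n-nh-\frac12\log n)/\sqrt n$ is then within $O(n^{-1/2})$ of a non-degenerate Gaussian law if $\Gamma$ is a non-elementary hyperbolic group, the mapping class group of a closed surface of genus at least 2, or $\mathrm{Out}(F_k)$ with $k\ge2$. It is within $O(n^{-1/2}\log^2n)$ if $\Gamma=SL_d(\mathbb Z)$.

**Notations.** We write $\bar X=X-\mathbb EX$. The Kolmogorov distance is $d_K$, and $\mathcal N$ is a standard Gaussian variable, with distribution function $\Phi$. The letters $c,C$ denote positive constants.

Since $e^{-A(x)}$ is the probability of visiting $x$, we have $0\le A(xy)\le A(x)+A(y)$ and $A\le-\log\mu$. By Kesten's theorem, the transition operator $P$ on $\ell^2(\Gamma)$ satisfies $\|P^n\|\le C\varrho^n$ with $\varrho<1$. Thus $\sum P^n$ is bounded, $h>0$, and $\mu^{*n}(e)\le\varrho^n$.

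We fix $q_0\ge1$ with $\mu^{*q_0}(e)>0$. By padding with loops, any finite set of $q_0$-th powers lies in the support of a single $\mu^{*q}$.

## II. HYPOTHESES AND STATEMENT OF THE RESULTS

We assume from now on that
$$\textbf{(M)}\qquad\sum_{g}\mu(g)\,|\log\mu(g)|^3<\infty .$$

**Hypothesis $(\mathcal H)$.** *There are a finite non-empty set $S$, contained in the support of some $\mu^{*q}$, and constants $C,r$ with the following property. For every probability $\nu$ on $\Gamma$, one can attach to each $x\in\Gamma$ two subsets $E^-(x),E^+(x)$ of $S$, of cardinality at most $|S|/10$, so that every $y$ with $\nu(y)>0$ has at most $C(1-\log\nu(y))^r$ factorisations*
$$y=xsz,\qquad s\in S\setminus\big(E^-(x)\cup E^+(z)\big).$$

For $\sigma>0$ put
$$\delta_n=d_K\Big(\frac{A_n-nh}{\sigma\sqrt n},\mathcal N\Big)+d_K\Big(\frac{I_n-nh-\frac12\log n}{\sigma\sqrt n},\mathcal N\Big).$$

**Theorem I.** *Under $(\mathcal H)$, the limit $\sigma^2=\lim \mathrm{Var}(A_n)/n$ exists and is positive. Moreover*
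$$\|A_n-nh\|_3+\|I_n-nh\|_3\le C\sqrt n, \tag{1}$$
*and $\delta_n=O(n^{-1/2}\log^2n)$.*

The weight of a finite path is the product of the $\mu$-probabilities of its steps. The paths from $x$ to $y$, of all lengths, have total weight $G(x^{-1}y)$. A *bridge* from $x$ to $y$ is such a path, chosen proportionally to its weight. We write $LE(\gamma)$ for the set of points of the chronological loop erasure of $\gamma$.

**Hypothesis $(\widetilde{\mathcal H})$.** *Hypothesis $(\mathcal H)$ holds, and there is a finite set $Q\subset\Gamma$ with the following property. Given the walk, let $\gamma$ be a bridge from $e$ to $Z_n$. With probability $1-O(n^{-1/2})$, the set $Z_kQ$ meets $LE(\gamma)$ for all but at most $n/16$ of the times $k\in[0,n]$.*

**Theorem II.** *Under $(\widetilde{\mathcal H})$, we have $\delta_n=O(n^{-1/2})$.*

Put $\ell_n=\log 2n$ under $(\mathcal H)$, and $\ell_n=1$ under $(\widetilde{\mathcal H})$.

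**Corollary II.1.** *For $0<\alpha<1$, the least cardinality $N_n(\alpha)$ of a set of $\mu^{*n}$-measure at least $\alpha$ satisfies*
$$\log N_n(\alpha)=nh+\sigma\sqrt n\,\Phi^{-1}(\alpha)+O(\ell_n^2).$$

**Remarks.**

1. Condition (M) is the Berry–Esseen condition for a memoryless source of law $\mu$. On a finitely generated group it follows from a third moment for a word metric. It also allows measures with no logarithmic moment.

2. The rate of Theorem II cannot be improved in general. For simple random walk on a free group, $I_n$ and $A_n$ are functions of the word length, so their laws have atoms of mass at least $cn^{-1/2}$.

3. Strassen's expansion for a memoryless source contains a term $-\frac12\log n$. Under $(\widetilde{\mathcal H})$ there is no such term.

4. We shall use *marked blocks*. Cut time into consecutive blocks of $q$ steps. Since $\mu^{*q}$ dominates a multiple of the uniform law on $S$, we can mark the blocks independently, with some probability $p>0$, so that the product of the steps of a marked block is uniform on $S$. Given the marks and all steps outside a family of marked blocks, the products over these blocks are independent and uniform.

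## III. EXAMPLES

### III.1. Application to discrete subgroups of $SL_d(\mathbb R)$

**Corollary III.1.** *If $\Gamma$ is discrete and Zariski dense in $SL_d(\mathbb R)$, $d\ge2$, then $(\mathcal H)$ holds with $r=d-1$. Hence $\delta_n=O(n^{-1/2}\log^2n)$.*

The classical limit theorems for random matrix products concern singular values, which do not determine $\mu^{*n}$. We know of no earlier central limit theorem for $I_n$ or $A_n$ for a general finitely supported measure on $SL_3(\mathbb Z)$. We do not know whether the logarithms can be removed here.

*Proof.* Put $\omega_i=e_1\wedge\dots\wedge e_i$, $J=2^d$ and $M=30dJ$. Let $B$ be the upper triangular subgroup.

*Choice of $S$.* The group $\Gamma$ contains an element $f=bab^{-1}$, where $a$ is real diagonal with strictly decreasing moduli [BL]. Choose $u_1,\dots,u_M\in\Gamma$ so that, with $b_j=u_jb$, the families $(b_j\omega_i)_j$ and $({}^tb_j^{-1}\omega_i)_j$ are in general linear position in $\Lambda^i\mathbb R^d$ for each $1\le i<d$. This is possible because each new $u_j$ need only avoid finitely many proper subvarieties. By compactness there is $c_0>0$ such that:

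(∗) *for every unit vector $v\in\Lambda^i\mathbb R^d$, at most $J$ members of either family have a scalar product with $v$ of modulus less than $c_0$.*

Take $S=\{s_j=b_ja^kb_j^{-1}\}$, with $k$ a large multiple of $q_0$. The constants below do not depend on $k$.

*Position of a product.* Write $x=k_xa_xl_x$, with $k_x,l_x\in SO(d)$ and $a_x$ positive diagonal with non-increasing entries. Let $\theta_i\le1$ be the ratio of its $(i+1)$-th entry to its $i$-th entry. Call $j$ *regular* for $x$ if all leading principal minors of $l_xb_j$ have modulus at least $c_0$. Then $l_xb_j=n_jp_j$, with $n_j$ lower unipotent and $p_j\in B$, both bounded. By (∗), at most $dJ$ indices are not regular.

Write $zB=k'_zB$ with $k'_z\in SO(d)$. Let $E^+(z)$ consist of the $s_j$ for which a leading principal minor of $b_j^{-1}k'_z$ has modulus less than $c_0$. Then $|E^+(z)|\le dJ$. For any other $j$, we have $s_jzB=b_j(a^kn'a^{-k})B$ with $n'$ bounded and lower unipotent. Now $a^kn'a^{-k}$ tends uniformly to the identity as $k\to\infty$. So if $j$ is also regular for $x$, the element $y=xs_jz$ satisfies
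$$yB=k_xa_x\tilde nB,\qquad \tilde n\text{ lower unipotent},\quad\|\tilde n-n_j\|\le\eta, \tag{2}$$
where $\eta$ is as small as we wish.

The matrix $k_xa_x\tilde na_x^{-1}$ is bounded, so (2) shows that it equals $k'_yp'$ with $p'\in B$ bounded. Hence
$$x=k'_ya_x\,(a_x^{-1}p'a_x)\,\tilde n^{-1}l_x\in k'_ya_x\Omega$$
for a fixed compact set $\Omega$. Since $\Gamma$ is discrete, $y$ and the integer parts of the $\log\theta_i$ leave only boundedly many choices for $x$.

*Counting the values of $\theta_i$.* Let $\xi_i(g)$ be the span of the first $i$ columns of $g$, and let $\nu_i$ be the image of $\nu$ under $\xi_i$. For $u$ lower unipotent, $\xi_i(u)$ is the graph of a linear map from $\mathbb R^i$ to $\mathbb R^{d-i}$. Applying $a_x$ multiplies each entry of this map by at most $\theta_i$, and its entry $u_{i+1,i}$ by exactly $\theta_i$. Thus, for bounded $u,u'$,
$$c\,\theta_i|u_{i+1,i}-u'_{i+1,i}|\le \mathrm{dist}\big(\xi_i(k_xa_xu),\xi_i(k_xa_xu')\big)\le C\theta_i\|u-u'\|. \tag{3}$$
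With $\omega_i'=e_1\wedge\dots\wedge e_{i-1}\wedge e_{i+1}$, we have
$$(n_j)_{i+1,i}=\frac{\langle\omega_i',l_xb_j\omega_i\rangle}{\langle\omega_i,l_xb_j\omega_i\rangle}.$$
By (∗), an interval of small fixed length contains this number for at most $J$ indices $j$. So, for a small constant $c_1$, the balls of radius $c_1\theta_i$ about the points $\xi_i(k_xa_xn_j)$, $j$ regular, overlap at most $J$ times. At most $2J$ of them carry more than half of the $\nu_i$-mass of their union.

Put the corresponding $s_j$, for all $i$, into $E^-(x)$, together with the non-regular ones. Then $|E^-(x)|\le3dJ=M/10$. If $s_j\notin E^-(x)\cup E^+(z)$ and $\eta$ is small, (2) and (3) give
$$\nu_i\big(\mathrm{Ball}(\xi_i(y),c_1\theta_i/2)\big)\le\tfrac12\,\nu_i\big(\mathrm{Ball}(\xi_i(y),C\theta_i)\big).$$
Every ball about $\xi_i(y)$ has mass between $\nu(y)$ and $1$. Such a halving can therefore occur for at most $C(1-\log\nu(y))$ integer parts of $\log\theta_i$. Multiplying over $1\le i<d$ proves $(\mathcal H)$. $\square$

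### III.2. Application to acylindrically hyperbolic groups

Here $\Gamma$ has a non-elementary isometric action on a geodesic hyperbolic space $(X,d)$, and the action is acylindrical [Os]. This means that, for each $t>0$, the number of elements moving two sufficiently distant points by at most $t$ is uniformly bounded.

**Corollary III.2.** *If $\Gamma$ is acylindrically hyperbolic, then $(\widetilde{\mathcal H})$ holds. Hence $\delta_n=O(n^{-1/2})$.*

Björklund [Bj] proved a central limit theorem for the Green metric on hyperbolic groups; see also [AS] for fluctuations of the drift on these groups. Mathieu and Sisto [MS] derived central limit theorems from deviation inequalities. They established these on acylindrically hyperbolic groups, including for the Green metric, under tail conditions that are at least exponential. Gilch [Gi] proved a central limit theorem for a Green-type functional on free products. Corollary III.2 gives the optimal rate, for $I_n$ as well as $A_n$, with no geometric moment.

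The pivots below come from Gouëzel [Go3]. Their use to locate the walk without moment conditions is due to Chawla, Forghani, Frisch and Tiozzo [CFFT], who obtain an entropy cost $o(n)$. We need a logarithmic cost, and we prove the required statements directly.

*Proof of Corollary III.2.* Fix $o\in X$, and put $|x|=d(o,xo)$ and $(x|y)=\frac12(|x|+|y|-|x^{-1}y|)$. Fix a small absolute constant $\varepsilon$, the inverse of an integer.

There are infinitely many independent loxodromic elements [Os, Th. 1.1]. Take suitable powers of at least $e^{8/\varepsilon}$ of them. We obtain a constant $K\ge1$, larger than the hyperbolicity constant, and for every large $L$ a set $S$ of $q_0$-th powers with $|S|\ge e^{8/\varepsilon}$ and
$$L\le|s|\le2L,\qquad (s|s')\le K,\qquad (s^{-1}|s'^{-1})\le K\qquad(s\ne s'\in S).$$
We shall constantly use
$$(a|c)\ge\min\{(a|b),(b|c)\}-K,\qquad (a|ab)=|a|-(a^{-1}|b),\qquad ((ab)^{-1}|b^{-1})=|b|-(a^{-1}|b).$$
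In particular, given $z$, at most one $s\in S$ has $(z|s)>2K$, and at most one has $(z|s^{-1})>2K$.

Let $C_0$ be an absolute constant exceeding those implied in the symbols $O(K)$ below. Choose $L\ge100K$ so large that acylindricity applies with $t=2C_0K+2$ to points at distance at least $L$. Then:

**(A)** *For a geodesic segment of length $l$, at most $C(1+l)$ pairs $(x,s)\in\Gamma\times S$ have both $xo$ and $xso$ within $C_0K$ of the segment.*

Indeed, round $xo$ and $xso$ to integer points of the segment. There are $O(1+l)$ possible outcomes. If $(x,s)$ and $(x',s)$ give the same outcome, then $x^{-1}x'$ moves $o$ and $so$ by at most $t$.

Put $\mathrm{Sh}(y,t)=\{z:(z|y)\ge t\}$, and let $\nu$ be a probability on $\Gamma$. A pair $w=(x,s)\in\Gamma\times S$ is *aligned* if $(x^{-1}|s)\le6K$. For an aligned pair, set
$$\mathcal K(w)=\mathrm{Sh}(xs,|xs|-30K)\ \subset\ \mathcal K^+(w)=\mathrm{Sh}(xs,|x|-9K),\qquad \nu[w]=\nu(\mathcal K(w)).$$
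We say that $w'$ *follows* $w$ if $\mathcal K^+(w')\subset\mathcal K(w)$. An aligned pair is *light* if
$$\nu\big(\mathrm{Sh}(xs,|x|+3K)\big)\le\tfrac12\,\nu\big(\mathrm{Sh}(x,|x|-7K)\big).$$
For fixed $x$, the sets on the left are contained in the set on the right. They are disjoint, because $(xs|xs')\le|x|+K$ for $s\ne s'$. So $(x,s)$ is light for all but at most two values of $s$.

**Lemma III.1.** *The following bounds hold uniformly in $\nu$.*

*(a) Given $y$ and $0<\alpha\le\beta$, at most $C(1+\log(\beta/\alpha))$ light pairs satisfy $y\in\mathcal K(w)$, $\nu[w]\ge\alpha$ and $\nu(\mathcal K^+(w))\le\beta$.*

*(b) If $\nu[w]>0$ and $T\ge0$, at most $C(1+T)e^T$ light pairs $w'$ follow $w$ and satisfy $\nu[w']\ge e^{-T}\nu[w]$.*

*Proof.* If $y\in\mathcal K(w)$, then $(y|xs)\ge|x|+5K$ and $(y|x)\ge|x|-7K$. Hence, for a pair as in (a),
$$\alpha\le\nu\big(\mathrm{Sh}(y,|x|+4K)\big)\le\tfrac12\nu\big(\mathrm{Sh}(y,|x|-8K)\big)\le\tfrac12\beta .$$
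A $12K$-separated set of values of $|x|$ thus has at most $\log_2(\beta/\alpha)$ elements. Both $xo$ and $xso$ are within $O(K)$ of $[o,yo]$, so (A) gives (a).

By (a), the sets $\mathcal K(w')$ in (b) cover each point of $\mathcal K(w)$ at most $C(1+T)$ times. Summing their measures gives (b). $\square$

We can now check $(\mathcal H)$, with $r=1$. Let $E^-(x)$ be the set of $s$ such that $(x,s)$ is not light, and let $E^+(z)=\{s:(s^{-1}|z)>2K\}$. If $s$ is in neither set, then $((xs)^{-1}|z)\le3K$, so $y=xsz\in\mathcal K(x,s)$. Apply Lemma III.1(a) with $\alpha=\nu(y)$ and $\beta=1$. Theorem I therefore applies, and we may use (1).

**Lemma III.2.** *Fix $v_0,\dots,v_M\in\Gamma$, and let $s_1,\dots,s_M$ be independent and uniform on $S$. Put $x_i=v_0s_1v_1\cdots s_{i-1}v_{i-1}$ and $y=x_Ms_Mv_M$. With probability at least $1-e^{-M}$, there are at least $(1-\varepsilon)M$ indices, called pivots, such that*
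$$(x_i,s_i)\text{ is aligned},\qquad(y|x_is_i)\ge|x_is_i|-4K,\qquad|x_j|\ge|x_is_i|-8K \tag{4}$$
*for every pivot $i$ and every pivot $j>i$.*

*Proof.* We discard indices by successive moves. At any stage, write $y=v'_0s'_1v'_1\cdots s'_bv'_b$, where the $s'_a$ are the retained letters. Put $u_a=v'_{a-1}s'_a$ and $u_{b+1}=v'_b$. Find the least $a$ at which one of the conditions
$$(v_{a-1}'^{-1}|s'_a)\le2K,\qquad(s_a'^{-1}|u_{a+1})\le2K \tag{5}$$
fails. If the first fails, discard $s'_a$. Otherwise discard $s'_a$, and also $s'_{a+1}$ if $a<b$.

We count the possible histories, as in entropy compression arguments. The position $a_t$ of the $t$-th move satisfies $a_{t+1}\ge a_t-1$. Hence $a_t+2t$ increases strictly within $[1,3M]$, and there are at most $16^M$ sequences of positions and types of moves. Each move involves only letters discarded then or earlier. Given the other letters involved, it allows at most one value of $s'_a$. A given history of $t$ moves therefore has probability at most $|S|^{-t}$. So more than $\varepsilon M$ indices are discarded with probability at most $16^M|S|^{-\varepsilon M/2}\le e^{-M}$.

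At the end, (5) holds for all $a$. In particular $|u_a|\ge(u_a^{-1}|s_a'^{-1})\ge|s'_a|-2K$. Put $y_a=u_1\cdots u_a$ and $z_a=u_{a+1}\cdots u_{b+1}$.

We show by induction that $(y_a^{-1}|s_a'^{-1})\ge|s'_a|-6K$, which is alignment. It holds for $a=1$. If it holds at $a<b$, then (5) gives $(y_a^{-1}|u_{a+1})\le3K$. Hence $(y_{a+1}^{-1}|u_{a+1}^{-1})\ge|s'_{a+1}|-5K$, and the claim holds at $a+1$. We also get $|y_{a+1}|\ge|y_a|+|s'_{a+1}|-8K$, which yields the third assertion of (4).

Next we show, by downward induction from $a=b$, that $(s_a'^{-1}|z_a)\le3K$. If this holds at $a+1$, then $(u_{a+1}^{-1}|z_{a+1})\le4K$. Hence $(u_{a+1}|z_a)\ge L-6K$, and (5) gives the claim at $a$. It follows that $(y_a^{-1}|z_a)\le4K$, which is the second assertion of (4). $\square$

Let $N$ be large, with $\varepsilon N$ a multiple of $q$, and put $T=(1-3\varepsilon)hN$. Cut a path $(Z_0,\dots,Z_m)$ into $M=\lfloor m/N\rfloor$ windows $[iN,(i+1)N]$. If $[iN,iN+\varepsilon N]$ contains a marked block, let $\tau_i$ be the starting time of the first one, let $s_i$ be its product, and put $w_i=(x_i,s_i)$ with $x_i=Z_{\tau_i}$.

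Given an integer $R$ and a finite set $\Sigma\ni e$, call the $i$-th window *good* if:

* **(g1)** $w_i$ exists, is light, and is a pivot when Lemma III.2 is applied to the selected blocks with $y=Z_m$;
* **(g2)** if $w_{i-1}$ exists, $\nu[w_{i-1}]>0$, and $w_i$ is light and follows $w_{i-1}$, then $\nu[w_i]<e^{-T}\nu[w_{i-1}]$;
* **(g3)** all steps of the window lie in $\Sigma$, and $x_i\in LE(Z_0,\dots,Z_m)\,\Sigma^R$.

**Lemma III.3.** *One can choose $N,R,\Sigma$, independently of $\nu$, so that with probability at least $1-Ce^{-cm}$ all but $O(\varepsilon M)$ windows are good. The implied constant is absolute, and $c,C$ do not depend on $\nu$.*

*Proof.* For $N$ large, the probability given the past that $w_i$ is missing or not light is at most $\varepsilon/2$. Azuma's inequality and Lemma III.2 then deal with (g1).

For (g2), condition on the past up to time $(i-1+\varepsilon)N$. By Lemma III.1(b), a failure requires the walk to enter a prescribed set of at most $C(1+T)e^T$ points after $j\in[(1-\varepsilon)N,N]$ further steps. For any set $E$ of that size, (1) gives
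$$\mu^{*j}(E)\le\mathbb P\big(I_j\le(1-2\varepsilon)hN\big)+|E|\,e^{-(1-2\varepsilon)hN}\le CN^{-3/2}.$$
The conditional probability of failure is thus at most $CN^{-1/2}\le\varepsilon/2$, and Azuma's inequality applies again.

For (g3), put $\theta=\varepsilon/N$. Loop erasure partitions the times into intervals, each of which is a loop, possibly trivial, based at a point of $LE$. A fixed family of disjoint intervals of total length at least $\theta m$ consists of loops with probability at most $\varrho^{\theta m}$. For $R$ large, there are at most $C\varrho^{-\theta m/2}$ families of disjoint intervals longer than $R$. So, outside an exponentially small event, the loops longer than $R$ have total length at most $\theta m$.

Finally choose $\Sigma$ so that, outside another exponentially small event, at most $\theta m/R$ steps are not in $\Sigma$. Then (g3) excludes only $O(\theta m)$ further windows. $\square$

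*End of the proof of Corollary III.2.* Take $n$ large, $\nu=\mu^{*n}$ and $y=Z_n$. The bridge $\gamma$ equals a given path ending at $z$ with probability equal to the weight of that path times $\mu^{*n}(z)/G(z)\le1$. Hence, for any set $\mathcal B$ of paths of length $m$,
$$\mathbb P(\gamma\in\mathcal B)\le\mathbb P\big((Z_0,\dots,Z_m)\in\mathcal B\big). \tag{6}$$
We mark the blocks of $\gamma$ using the conditional law of the marks given the steps. Then (6) also holds for marked paths.

By (1), we have $A_n\ge(1-\varepsilon)hn$ and $I_n\le(1+\varepsilon)hn$, except with probability $Cn^{-3/2}$. By (6) and (1), the probability that these bounds hold and $\gamma$ has length at most $(1-2\varepsilon)n$ is at most
$$\sum_{m\le(1-2\varepsilon)n}\mathbb P\big(A_m\ge(1-\varepsilon)hn\big)\le Cn^{-1/2}.$$
Now sum the bound of Lemma III.3 over the larger lengths. With probability $1-O(n^{-1/2})$, we have $I_n\le(1+\varepsilon)hn$, the bridge is longer than $(1-2\varepsilon)n$, and both the walk and the bridge satisfy the conclusion of that lemma. We work on this event.

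For a pivot $w$ of either path, $y\in\mathcal K(w)$, so
$$\lambda(w):=-\log\nu[w]\in[0,(1+\varepsilon)hn].$$
Let $w=(x,s)$ and $w'=(x',s')$ be pivots, of the same path or not, with $|x'|\ge|xs|-8K$. By (4), $(xs|x's')\ge|xs|-5K$. Therefore
$$|x'|\ge|xs|-8K\ \Longrightarrow\ w'\text{ follows }w\ \Longrightarrow\ \lambda(w')\ge\lambda(w). \tag{7}$$

If windows $i-1$ and $i$ of a path are good, (g2) gives $\lambda(w_i)\ge\lambda(w_{i-1})+T$. The corresponding intervals $(\lambda(w_i)-T,\lambda(w_i)]$ are disjoint, lie in $[0,(1+\varepsilon)hn]$, and have total length at least $(1-O(\varepsilon))hn$. This holds for both paths. So all but $O(\varepsilon n/N)$ intervals of the walk meet an interval of the bridge.

Hence, for all but $O(\varepsilon n/N)$ indices $i$, windows $i-6,\dots,i+6$ of the walk are good, and some good window of the bridge has a pair $w'=(x',s')$ with
$$\lambda(w_{i-1})<\lambda(w')<\lambda(w_{i+1}).$$
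By (7), $|x'|\ge|x_{i-1}|-2L$ and $|x's'|\le|x_{i+1}|+4L$. By (4), the lengths $|x_j|$ of successive pivots increase by at least $4L/5$. Thus $|x'|$ and $|x's'|$ lie between $|x_{i-6}|$ and $|x_{i+6}|$.

The four points $x'o$, $x's'o$, $x_{i\pm6}o$ are within $O(K)$ of $[o,yo]$. The first two are therefore within $O(K)$ of $[x_{i-6}o,x_{i+6}o]$. Since $x_{i-6}^{-1}x_{i+6}\in\Sigma^{13N}$, property (A) places $x_{i-6}^{-1}x'$ in a fixed finite set $Q_1$.

Put $Q=(\Sigma^{7N})^{-1}Q_1(\Sigma^R)^{-1}$. By (g3), $Z_kQ$ meets $LE(\gamma)$ for every $k$ in window $i$. There are $O(\varepsilon n)$ remaining times, which is at most $n/16$ for our choice of $\varepsilon$. $\square$

## IV. PROOF OF THE THEOREMS

Write $A(u,v)=A(Z_u^{-1}Z_v)$, $a_n=\mathbb EA_n$ and $V_n=\mathrm{Var}A_n$. The defects of additivity are
$$D(x,y)=A(x)+A(y)-A(xy)\ge0,\qquad D_{k,m}=A(-k,0)+A(0,m)-A(-k,m).$$

### IV.1. Inequalities on the Green function

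This paragraph uses neither $(\mathcal H)$ nor $(\widetilde{\mathcal H})$. For the volume bound contained in (b), compare [BB].

**Lemma IV.1.**

*(a) $\mu^{*n}(x)\le Cn^{-1/2}e^{-A(x)}$ for all $x$ and $n\ge1$.*

*(b) If $A\le a$ on $Y\subset\Gamma$, then $|Y|\le Ce^a\,\mathbb P(\exists m\ge0:Z_m\in Y)$.*

*(c) We have*
$$\sup_a\mathbb P(a\le A_n\le a+1)\le\frac C{\sqrt n},\qquad d_K\big(I_n-\tfrac12\log n,A_n\big)\le\frac C{\sqrt n},\qquad\|I_n-A_n\|_3\le C\log2n .$$

*Proof.* (a) Write $\mu^{*q_0}=\beta\delta_e+(1-\beta)\mu'$ with $0<\beta<1$. Then $\mu^{*q_0k}=\sum_jb_{k,j}\mu'^{*j}$, where the binomial weights satisfy $b_{k,j}\le C(k+1)^{-1/2}$ and $\sum_kb_{k,j}=1/(1-\beta)$. Hence $\mu^{*q_0k}\le C(k+1)^{-1/2}\sum_l\mu^{*q_0l}$. Convolve with $\mu^{*i}$ for $0\le i<q_0$.

(b) We may assume $Y$ finite. For $y\in Y$, let $f(y)$ be the probability that the walk from $y$ never returns to $Y$, and set $f=0$ off $Y$. Decomposing at the last visit gives
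$$\mathbb P_x(\text{visit }Y)=\sum_{y\in Y}G(x^{-1}y)f(y). \tag{8}$$
Sum over $x\in Y$. Since $\sum P^n$ is bounded, $|Y|\le C|Y|^{1/2}\|f\|_2$. As $f\le1$, we get $|Y|\le C\sum f$. Now use (8) with $x=e$.

(c) Put $R_n=I_n-A_n-\frac12\log n$. By (a), $R_n\ge-C$. By (b), at most $Ce^a$ points have $A\le a+1$. Hence, for all real $u$,
$$\mathbb P(a\le A_n\le a+1,\ R_n\ge u)\le Ce^{-u}n^{-1/2}.$$
Taking $u=-C$ gives the first bound. Summing over the intervals $[a-j-1,a-j]$, with $u=j$, gives $\mathbb P(A_n\le a<A_n+R_n)\le Cn^{-1/2}$. The opposite crossing requires $a<A_n\le a+C$. This proves the second bound. For $u\ge0$,
$$\mathbb P(R_n\ge u)\le\mathbb P(A_n>ne^{u/2})+C\sqrt n\,e^{-u/2}\le C\sqrt n\,e^{-u/2},$$
which gives the third. $\square$

In particular $a_n/n\to h$, and $a_n\ge nh$ by subadditivity.

**Lemma IV.2.** *If $A'_m$ is a copy of $A_m$ independent of $A_k$, then*
$$d_K(A_{k+m},A_k+A'_m)\le C(1+a_k-kh)\,m^{-1/2}.$$

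*Proof.* Fix $x$ and $u>0$. Put $Y=\{y:D(x,y)\ge2u\}$ and $Y'=\{y:D(x,y)\le u\}$. Let $\mathcal E$ be the event that the walk visits $Y'$ infinitely often. Since $\mathcal E$ is shift invariant, (8) has an analogue for the probability of visiting a finite set and realising $\mathcal E$.

We compare the starting points $e$ and $x^{-1}$ using $G(xy)=e^{D(x,y)-A(x)}G(y)$. Exhausting $Y$ and $Y'$ by finite sets gives
$$\mathbb P_e(\text{visit }Y,\ \mathcal E)\le e^{A(x)-2u}\,\mathbb P_{x^{-1}}(\mathcal E)\le e^{A(x)-2u}\,\mathbb P_{x^{-1}}(\text{visit }Y')\le e^{-u}.$$
Off $\mathcal E$ we have $\liminf_lD(x,Z_l)\ge u$. Integrate in $u$, then in $x$ against $\mu^{*k}$. Fatou's lemma yields
$$\mathbb E\sup_lD_{k,l}\le2+2\liminf_l\,(a_k+a_l-a_{k+l})\le2+2(a_k-kh). \tag{9}$$

Now fix $x$ and $a$, and put $b=a-A(x)$. If $A(xy)\le a<A(x)+A(y)$, then $y$ belongs to one of the sets
$$Y_j=\{y:\ b+j<A(y)\le b+j+1,\ D(x,y)\ge j\},\qquad j\ge0 .$$
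Lemma IV.1(a),(b) give $\mu^{*m}(Y_j)\le Cm^{-1/2}\,\mathbb P(\sup_lD(x,Z_l)\ge j)$. Sum over $j$, integrate in $x$, and apply (9). $\square$

### IV.2. Estimates on the defects

**Lemma IV.3.** *Under $(\mathcal H)$, $\|D_{k,m}\|_3\le C\log(k+m)$ for $k,m\ge1$.*

*Proof.* Let $n=k+m$. By Lemma IV.1(c), it suffices to bound
$$\Delta=\log\frac{\mu^{*n}(Z_n)}{\mu^{*k}(Z_k)\,\mu^{*m}(Z_k^{-1}Z_n)}\ge0 .$$
Apply $(\mathcal H)$ with $\nu=\mu^{*n}$. Let $\mathcal C(y)$ consist of $e$ and the left factors $x$ of the factorisations counted there. Let $\kappa\le k$ be the least $j\ge0$ with $Z_{k-j}\in\mathcal C(Z_n)$. We claim that
$$\mathbb P(\kappa>j\mid g_1,\dots,g_{k-j})\le Ce^{-cj}. \tag{10}$$

Outside an event of this probability, $[k-j,k]$ contains at least $cj$ marked blocks. Condition on the marks and on the steps outside these blocks. Each of these blocks gives a factorisation $Z_n=xsz$. When they are revealed from left to right, each has $s\in E^-(x)$ with conditional probability at most $1/10$. When they are revealed from right to left, the same holds for $s\in E^+(z)$. By Azuma's inequality, outside an exponentially small event, each kind of failure affects at most a third of the blocks. Some block then has $x\in\mathcal C(Z_n)$, which proves (10).

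Define a probability on $\Gamma$ by
$$\pi_y(x)=\frac1{|\mathcal C(y)|}\sum_{x'\in\mathcal C(y)}\sum_{j\ge0}2^{-j-1}\mu^{*j}(x'^{-1}x).$$
Since $e^{-\Delta}$ is the conditional probability of the value $Z_k$ given $Z_n$, we have $\mathbb E[e^\Delta\pi_{Z_n}(Z_k)]\le1$. So $\Delta\le-\log\pi_{Z_n}(Z_k)+U$, where $U\ge0$ and $\mathbb P(U>u)\le e^{-u}$. With $\iota_i=-\log\mu(g_i)$,
$$-\log\pi_{Z_n}(Z_k)\le C+r\log(1+I_n)+\kappa\log2+\sum_{j=0}^{k-1}\iota_{k-j}\mathbf 1_{\kappa>j}.$$
By (10) and (M), the last two terms are bounded in $L^3$. Finally $I_n\le\sum_{i=1}^n\iota_i$ gives $\|\log(1+I_n)\|_3\le\log n+C$. $\square$

The next proof uses the dyadic decomposition of [MS].

**Lemma IV.4.** *Under $(\mathcal H)$, we have $\|\bar A_n\|_3\le C\sqrt n$ and $V_n/n\to\sigma^2>0$. Moreover $\bar A_n=Y_1+Y_2$, with*
$$\|Y_1\|_4\le Cn^{1/2}\log^22n,\qquad\|Y_2\|_3\le Cn^{1/3}\log^22n. \tag{11}$$

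*Proof.* Cut $[0,n]$ into intervals of length $b$, the last possibly shorter, and merge neighbours in pairs repeatedly. Stage $l\ge1$ produces at most $2n/(2^lb)$ independent defects, each of $L^3$ norm at most $C\log(2^lb)$. Rosenthal's inequality [Pe] at each stage gives
$$\Big\|\bar A_n-\sum_{[u,v]}\bar A(u,v)\Big\|_3\le C\sqrt{n/b}\,\log2b,$$
where the sum runs over the initial intervals.

Taking $b=1$ proves the moment bound. Letting $n\to\infty$ and then $b\to\infty$ shows that $V_n/n$ converges. The limit is positive, because Chebyshev's inequality and Lemma IV.1(c) give $\frac34\le C(1+\sqrt{V_n})/\sqrt n$.

With $b=1$, the variable $\bar A_n$ is a sum of $O(\log2n)$ terms. Each term is a sum of at most $n$ independent centred variables of $L^3$ norm $O(\log 2n)$. Split each variable according to whether its modulus exceeds $\sqrt n$, and centre both parts. Rosenthal's inequality bounds the sum of the small parts by $Cn^{1/2}\log2n$ in $L^4$, and the sum of the large parts by $Cn^{1/3}\log2n$ in $L^3$. This gives (11). $\square$

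**Lemma IV.5.** *Assume $(\widetilde{\mathcal H})$, and let $n_1=\lfloor n/2\rfloor$, $n_2=\lceil n/2\rceil$. For $1\le m\le n_1$,*
$$\|D_{n_1,n_2}-D_{m,m}\|_2\le Cm^{-1/13}.$$

*Proof.* Consider times $u_1\le u_2<u_3\le u_4$ with $u_3-u_2=k$ and $u_4-u_1\le4k$. Put $z_i=Z_{u_i}$, $G_{ij}=G(z_i^{-1}z_j)$ and
$$X=\log\frac{G_{13}G_{24}}{G_{14}G_{23}}.$$
This is a difference of two defects, so $\|X\|_3\le C\log2k$.

Given the walk, let $\gamma,\gamma'$ be independent bridges from $z_1$ to $z_3$ and from $z_2$ to $z_4$. Let $\pi_1$ be the conditional probability that $\gamma'$ avoids $LE(\gamma)$. Define $\pi_2$ likewise, with $z_3$ and $z_4$ exchanged. Fomin's identity [Fo, Th. 6.1], for a $2\times2$ minor, reads
$$G_{13}G_{24}-G_{14}G_{23}=G_{13}G_{24}\,\pi_1-G_{14}G_{23}\,\pi_2 . \tag{12}$$

We show that $\mathbb E\pi_i\le Ck^{-1/2}$. By $(\widetilde{\mathcal H})$, except with probability $Ck^{-1/2}$, there are at least $k/2$ times $u\in[u_2,u_3]$ at which $Z_uQ$ meets both $LE(\gamma)$ and $\gamma'$. Except with probability $Ck\varrho^{\sqrt k}$, the walk makes no loop longer than $\sqrt k$ in $[u_2,u_3]$. Then $\gamma'$ visits at least $c\sqrt k$ points of $LE(\gamma)Q^{-1}Q$.

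Given the walk and $\gamma$, the bridge $\gamma'$ is a Markov chain. Let $z$ be its target. From a point $x$, it follows a prescribed path to $x'$ with probability equal to the weight of that path times
$$G(x'^{-1}z)/G(x^{-1}z)\ge e^{-A(x'^{-1}x)}.$$
From any point of $LE(\gamma)Q^{-1}Q$, it therefore hits $LE(\gamma)$ within a bounded number of steps with probability at least $c$. The probability of making $c\sqrt k$ such visits without a hit is at most $Ce^{-c\sqrt k}$. This proves the bound on $\mathbb E\pi_i$.

By (12), $|X|\le2(\pi_1+\pi_2)$ when $\pi_1,\pi_2\le\frac12$. On the complementary event we use Hölder's inequality. We obtain $\mathbb EX^2\le Ck^{-1/6}\log^22k$, so $\|X\|_2\le Ck^{-1/13}$.

Finally, pass from $(m,m)$ to $(n_1,n_2)$ by doubling the two indices alternately, stopping each at its final value. Every non-trivial increment of $D$ has the form $\pm X$ with $k=2^jm$, and each $j$ occurs at most twice. Summing over $j$ proves the lemma. $\square$

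By Lemma IV.3, or by Lemma IV.5 with $m=1$, we have $\|D_{n_1,n_2}\|_2\le C\ell_n$ under either hypothesis. Also
$$2a_n-a_{2n}=\mathbb ED_{n,n},\qquad \big|\sqrt{V_{2n}}-\sqrt{2V_n}\big|\le\|D_{n,n}\|_2 .$$
Telescoping along $n,2n,4n,\dots$ gives
$$0\le a_n-nh\le C\ell_n,\qquad|V_n-n\sigma^2|\le C\ell_n\sqrt n . \tag{13}$$
Together with Lemmas IV.1(c) and IV.4, this proves (1) under $(\mathcal H)$ alone.

### IV.3. A bound on the characteristic functions

Put $\psi_n(t)=\mathbb Ee^{it(A_n-nh)}$ and $\chi_n(t)=e^{-n\sigma^2t^2/2}$. For Markov chains, a bound of the following form is proved in [He] and then upgraded through the multiplicative structure of the characteristic functions. Here that structure comes from Lemma IV.2 instead of a spectral gap.

**Proposition IV.1.** *For $n\ge1$ and $|t|\le1$, we have $|\psi_n(t)-\chi_n(t)|\le C\ell_n^2|t|$.*

*Proof.* Suppose first that $nt^2\le1$. Put $\varphi_n=\mathbb Ee^{it\bar A_n}$ and $d_n=|\varphi_n-e^{-V_nt^2/2}|$. Then $d_1\le C|t|^3$.

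For $n\ge2$, take $n_1,n_2$ as in Lemma IV.5, and put $D=D_{n_1,n_2}$ and $Y=\bar A(-n_1,0)+\bar A(0,n_2)$. The variable $Y-\bar D$ has the law of $\bar A_n$. Hence
$$v:=V_n-V_{n_1}-V_{n_2}=\mathbb E\bar D^2-2\mathbb E[Y\bar D]=O(\ell_n\sqrt n).$$
Let $F(y)=e^{ity}-1-ity$. Expanding $e^{-it\bar D}$ to second order, and using Lemmas IV.3 and IV.4, we get
$$\varphi_n=\varphi_{n_1}\varphi_{n_2}-\tfrac12t^2v-it\,\mathbb E[\bar DF(Y)]+O\big(|t|^3\sqrt n\log^22n\big).$$
Moreover $e^{-V_nt^2/2}=e^{-(V_{n_1}+V_{n_2})t^2/2}-\frac12t^2v+O(|v|nt^4)$. Therefore
$$d_n\le d_{n_1}+d_{n_2}+|t|\,\big|\mathbb E[\bar DF(Y)]\big|+C|t|^3\sqrt n\log^22n+Ct^4n^{3/2}\ell_n. \tag{14}$$

Under $(\mathcal H)$, the bound $|F(y)|\le t^2y^2$ and Hölder's inequality give $|\mathbb E[\bar DF(Y)]|\le Ct^2n\log2n$.

Under $(\widetilde{\mathcal H})$ we gain a power of $n$. Let $m=\lfloor\sqrt{n_1}\rfloor$, $D_0=D_{m,m}$ and $X=\bar D-\bar D_0$. Decompose $Y=Y_1+Y_2$ as in (11). By Lemmas IV.3 and IV.5,
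$$\mathbb E\big[|X|Y^2\big]\le2\|X\|_2\|Y_1\|_4^2+2\|X\|_3\|Y_2\|_3^2\le Cn^{1-1/27}.$$
The variable $W=\bar A(-n_1,-m)+\bar A(m,n_2)$ is independent of $D_0$, and $\|Y-W\|_3\le Cn^{1/4}$. Since $|F'(y)|\le t^2|y|$,
$$\big|\mathbb E[\bar D_0F(Y)]\big|=\big|\mathbb E[\bar D_0(F(Y)-F(W))]\big|\le Ct^2n^{3/4}\log2n .$$
Thus $|\mathbb E[\bar DF(Y)]|\le Ct^2n^{1-1/27}$ in this case.

Now iterate (14). At depth $j$ there are at most $2^j$ error terms, with indices of order $n2^{-j}$. Under either hypothesis the total is
$$d_n\le C\ell_n^2\,n|t|^3\le C\ell_n^2|t| .$$
By (13), replacing $a_n$ by $nh$ and $V_n$ by $n\sigma^2$ costs at most $C\ell_n|t|$. This proves the proposition when $nt^2\le1$.

Suppose next that $n>k:=\lfloor t^{-2}\rfloor$. By (13),
$$|\psi_n-\psi_{n-k}\psi_k|\le|t|\,\mathbb ED_{n-k,k}\le C\ell_n|t| .$$
Since $\chi_k(t)\le e^{-\sigma^2/4}$, we deduce
$$|\psi_n-\chi_n|\le e^{-\sigma^2/4}\,|\psi_{n-k}-\chi_{n-k}|+C\ell_n^2|t| .$$
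Iterating this inequality completes the proof. $\square$

### IV.4. Proof of Theorems I and II

For $n$ large, write $n=k_1+k_2+k_3$ with $k_i\ge n/4$. Let $S_n$ be the sum of independent copies of $A_{k_1},A_{k_2},A_{k_3}$. Two applications of Lemma IV.2, together with (13), give
$$d_K(A_n,S_n)\le C\ell_nn^{-1/2}.$$

The Fourier transform of $(1-|t|/2)_+$ is $O(1/(1+u^2))$. So, with $A_k'$ an independent copy of $A_k$, Lemma IV.1(c) gives
$$\int_{-1}^1|\psi_k(t)|^2dt\le C\,\mathbb E\frac1{1+(A_k-A'_k)^2}\le\frac C{\sqrt k}.$$
The same bound holds for $\int\chi_k^2$. By Proposition IV.1,
$$\int_{-1}^1\frac{|\psi_{k_1}\psi_{k_2}\psi_{k_3}-\chi_n|}{|t|}\,dt\le C\ell_n^2\sum_{i=1}^3\int_{-1}^1\big(|\psi_{k_i}|^2+\chi_{k_i}^2\big)\,dt\le\frac{C\ell_n^2}{\sqrt n}.$$
The density of $\sigma\sqrt n\,\mathcal N$ is $O(n^{-1/2})$. Esseen's smoothing inequality [Pe] therefore gives
$$d_K(S_n-nh,\ \sigma\sqrt n\,\mathcal N)\le C\ell_n^2n^{-1/2}.$$
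The same bound follows for $A_n$, and Lemma IV.1(c) transfers it to $I_n-\frac12\log n$. Thus $\delta_n=O(\ell_n^2n^{-1/2})$, which proves both theorems. $\square$

*Proof of Corollary II.1.* Put $b_\pm=nh+\sigma\sqrt n\,\Phi^{-1}(\alpha)\pm C_1\ell_n^2$, with $C_1$ large, and let $n$ be large. The set $\{A\le b_+\}$ has $\mu^{*n}$-measure at least $\alpha$. By Lemma IV.1(b) it has at most $Ce^{b_+}$ elements. Conversely, if $|E|\le e^{b_-}$, Lemma IV.1(a) gives
$$\mu^{*n}(E)\le\mathbb P(A_n\le b_-)+Cn^{-1/2}<\alpha .\qquad\square$$
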